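\documentclass[12pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}

\title{A switching process on Steiner triple systems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A Pasch switch replaces four triples of a Steiner triple system by four other triples covering the same pairs. Many systems admit no such switch. Cameron proposed a Markov chain which avoids this difficulty by allowing one triple to have multiplicity $-1$, and conjectured that it connects all Steiner triple systems on a given set of $n$ points.

We prove this for all sufficiently large $n$, and show that $O(n^3)$ moves suffice to pass between any two systems. Hence, from any starting system, the chain samples Steiner triple systems uniformly in the long run.
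\end{abstract}

\section{Introduction}

Random graphs with given degrees can be generated by making small random changes to an initial graph. It is natural to try the same for designs, but designs are so rigid that it is not clear which of them can be reached. We consider this question for the most basic class of designs.

A \emph{Steiner triple system} of order $n$, or simply a \emph{system}, is a set of triples from $[n]$, called \emph{blocks}, which covers every pair exactly once. Systems exist precisely when $n\equiv1,3\pmod 6$, and such $n$ are called \emph{admissible}. There are $((1+o(1))n/e^2)^{n^2/6}$ of them~\cite{Kee}. We write $xyz$ for $\{x,y,z\}$.

Cameron~\cite{Cam} adapted to this setting the chain of Jacobson and Matthews~\cite{JM} for Latin squares. A \emph{state} is a function $f$ from triples to $\{-1,0,1\}$ which takes the value $-1$ at most once and satisfies $\sum_z f(xyz)=1$ for every pair $xy$. A state without a negative triple is a system. The other states are \emph{improper}.

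\begin{center}
\fbox{\parbox{0.9\textwidth}{
\textbf{A move.} If $f$ is a system, choose a triple $xyz$ which is not a block. Otherwise let $xyz$ be the negative triple.

Choose $x',y',z'$ with $f(x'yz)=f(xy'z)=f(xyz')=1$.

Add 1 to the values at $xyz,\ xy'z',\ x'yz',\ x'y'z$.

Subtract 1 from the values at $x'yz,\ xy'z,\ xyz',\ x'y'z'$.}}
\end{center}

The six points are necessarily distinct, the result is a state, and the move can be undone by another move. We call the signed sum of the eight triples an \emph{octahedron}. A move between two systems is a \emph{Pasch switch}. Write $f\sim g$ if some sequence of moves leads from $f$ to $g$.

\emph{Cameron's chain} makes all its choices uniformly at random. It can sample uniformly only if $S\sim S'$ for all systems $S,S'$ on $[n]$. This was conjectured in~\cite{Cam}, and is stated in this form by Drizen, Grannell and Griggs~\cite{DGG}. Our main result, proved in Section~\ref{sec:irr}, settles the conjecture for all but finitely many orders.

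\begin{theorem}\label{thm:main}
There is an $n_0$ such that, for every admissible $n\ge n_0$, any two Steiner triple systems on $[n]$ are joined by a sequence of $O(n^3)$ moves.
\end{theorem}

\begin{corollary}\label{cor}
Let $n\ge n_0$, and start the lazy version of Cameron's chain at any system. Conditional on being at a system, its distribution converges to the uniform distribution on all systems on $[n]$.
\end{corollary}

\subsection{Other moves and earlier work}

Pasch switches alone do not connect all systems, since some systems admit none. A larger family of operations is given by the cycle switches~\cite{GGM}, defined in Section~\ref{sec:sw}. A computation of Kaski, M\"akinen and \"Osterg{\aa}rd~\cite{KMO} shows that these connect all isomorphism classes of order 19. However, on the so-called perfect systems a cycle switch only relabels the points.

The closest work is~\cite{DGG}. It shows that Cameron's moves realise all relabellings and many small trades, and also that some trades cannot be carried out by these moves on their own. The analogue of Theorem~\ref{thm:main} for Latin squares was proved in~\cite{JM}, and Drizen~\cite{Dri} extended it to other parameters. For Latin squares, a negative entry can always be removed by following an alternating path in a bipartite graph. For triple systems the corresponding graph need not be bipartite, and odd cycles can block the removal.

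Our plan comes from the proof by Cooper, Dyer and Greenhill~\cite{CDG} that triangle switches connect all cubic graphs. They use switches to assemble small configurations until the graph falls into independent pieces. They then exchange labels between pieces, and deal separately with a small leftover piece. We assemble configurations until the system falls into a Latin square and three subsystems, and continue inside the subsystems.

The main new step is to show that configurations can be assembled in an \emph{arbitrary} system. We use Ramsey's theorem to find points at which the parity obstruction is absent. Switching between points of one class, so that the types of blocks are preserved, is familiar from embedding problems~\cite{BH}. The gadget in Section~\ref{sec:small} borrows the idea of octahedra with two states, and of fake edges, from absorber constructions such as~\cite{DP}.

Besides the product Ramsey theorem~\cite{GRS} and the K\H{o}v\'ari--S\'os--Tur\'an theorem, we use the following published results.

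\begin{itemize}
\item[(F1)] Regard a Latin square of order $m$ as a triangle decomposition of $K_{m,m,m}$. Any two are joined by $O(m^3)$ moves which involve only triples meeting all three parts~\cite{JM}.
\item[(F2)] An integer-valued function on the triples of a set, which sums to zero over the triples containing any given pair, is a sum of octahedra on that set~\cite{GJ,GLL}.
\item[(F3)] If $r$ and $u\ge 2r+1$ are admissible, then some system of order $u$ has a subsystem of order $r$~\cite{DW}.
\item[(F4)] Let $N$ be large. A graph of order $N$ and minimum degree at least $0.99N$ has a triangle decomposition if its degrees are even and its number of edges is divisible by 3~\cite{BKLO}. A spanning subgraph of $K_{N,N,N}$ has one if each vertex has the same number of neighbours, at least $0.99N$, in the two other parts~\cite{BKLOT,BD}.
\end{itemize}

Section~\ref{sec:sw} builds two operations out of moves. Section~\ref{sec:ass} uses them to assemble configurations. Theorem~\ref{thm:main} is proved in Section~\ref{sec:irr}, and Corollary~\ref{cor} in Section~\ref{sec:long}.

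\section{Two kinds of switch}\label{sec:sw}

In a system, let $a\circ b$ be the third point of the block containing $a$ and $b$. The \emph{link} $M_a$ is the perfect matching on $[n]\setminus\{a\}$ formed by the pairs $xy$ such that $axy$ is a block. Its edges are called \emph{$a$-edges}.

On $[n]\setminus\{a,b,a\circ b\}$, the $a$-edges and $b$-edges form a union $H_{ab}$ of alternating cycles. A set $R$ is \emph{$ab$-closed} if it is the vertex set of a union of these cycles. To \emph{switch $a,b$ on $R$} is to interchange the $a$-edges and the $b$-edges in $R$. This gives another system. For $w\ne a,b$, it applies the transposition $(a\,b)$ to $M_w$ if $w\in R$, and otherwise leaves $M_w$ unchanged.

\begin{lemma}\label{lem:path}
Let $S$ be a system, and let $w_1\cdots w_{2l}$ be a path in $H_{ab}$ which begins and ends with $a$-edges. Form $f$ from $S$ by interchanging the $a$-edges and $b$-edges of the path, adding 1 at $aw_1w_{2l}$ and subtracting 1 at $bw_1w_{2l}$. Then $f$ is reached from $S$ in $l-1$ moves. In particular, a switch on a closed set takes $O(n)$ moves.
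\end{lemma}

\begin{proof}
If $l=1$ then $f=S$. Otherwise apply induction to $w_2\cdots w_{2l-1}$, with $a$ and $b$ interchanged. In the resulting state the triples $bw_2w_{2l-1}$, $aw_1w_2$ and $aw_{2l-1}w_{2l}$ have value 1. The triple $aw_2w_{2l-1}$ is a non-block of $S$ if $l=2$, and is negative if $l>2$. The move determined by these four triples gives $f$. When $w_1w_{2l}$ is a $b$-edge, $f$ is the result of switching a cycle.
\end{proof}

Switching all of $H_{ab}$ transposes the labels $a$ and $b$. So any relabelling takes $O(n^2)$ moves.

The second operation cuts a cycle at two points. We call it a \emph{double switch}.

\begin{lemma}\label{lem:double}
Let $a,b,y,y'$ be distinct points of a system $S$. Suppose that $y,y'$ lie at even distance on a cycle of $H_{ab}$, and that $a,b$ lie at even distance on a cycle of $H_{yy'}$. Let $\alpha$ be either arc from $y$ to $y'$ on the first cycle. Then $O(n)$ moves, changing only triples which meet $\{a,b,y,y'\}$, give a system $S'$ with the following property. Every other link $M_w$ is changed only by the transpositions $(a\,b)$ and $(y\,y')$, and $(a\,b)$ is applied exactly when $w$ is interior to $\alpha$.
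\end{lemma}

\begin{proof}
As $\alpha$ has even length, we may suppose that its first and last edges come from blocks $ays$ and $by't$. Let $\beta$ be the arc of $H_{yy'}$ from $a$ to $b$ whose first edge comes from $ays$. It also has even length, so its last edge comes from $by't$. If $s=t$, take $S'=S$.

Otherwise, interchange the $a$-edges and $b$-edges of $\alpha$ between $s$ and $t$. Interchange the $y$-edges and $y'$-edges of $\beta$ between $s$ and $t$. Finally, replace $ays,\ by't$ by $by's,\ ayt$. The new blocks cover the same pairs as the old ones, so we have a system $S'$. The transposition $(a\,b)$ has been applied to the links of the interior points of $\alpha$, and $(y\,y')$ to those of $\beta$.

Apply Lemma~\ref{lem:path} in $S$ to the part of $\alpha$ from $y$ to $t$. Next apply it in $S'$, for the pair $y',y$, to the path which goes from $b$ to $s$ and then follows $\beta$ to $t$. Both applications give the same state. It is obtained from $S$ by making the interchange on $\alpha$ between $s$ and $t$, adding $bys$ and $ayt$, and subtracting $ays$ and $byt$. Hence $S\sim S'$.
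\end{proof}

We will also use a simple observation.
\begin{itemize}
\item[$(*)$] Suppose that $v,v'$ lie at even distance on a cycle of $H_{cd}$, and that $(v\,v')$ is applied to exactly one of $M_c,M_d$. Then the cycle splits in two. Each new cycle consists of the interior of one arc from $v$ to $v'$, together with one of $v,v'$.
\end{itemize}
Indeed, each arc has a $c$-edge at one end and a $d$-edge at the other, so the transposition closes it up.

\section{Assembling configurations}\label{sec:ass}

We partition the points into \emph{classes} in one of two ways. The \emph{trivial} partition has one class. A \emph{standard} partition has classes $A_1,A_2,A_3,Z$ of sizes $m,m,m,r$. Here $m$ is the largest multiple of 6 not exceeding $0.3n$, and $r=n-3m$. Note that $r$ and $m+r$ are admissible.

The \emph{type} of a block is the multiset of the classes of its points. For a standard partition, the \emph{good} types are
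\[
A_1A_2A_3,\qquad A_iA_iA_i,\qquad A_iA_iZ,\qquad ZZZ,
\]
and the other twelve types are \emph{bad}. For the trivial partition the only type is good. A system is \emph{rich} if it has at least $10^{-4}n^2$ blocks of each good type.

Let $E\subseteq M_a$. If $a\in A_i$, we call $E$ \emph{balanced} when it has equally many ends in the two classes $A_j$ with $j\ne i$. If $a\in Z$, we call $E$ balanced when it has an even number of ends in each class. For the trivial partition every $E$ is balanced. A whole link is always balanced, and so is a single edge coming from a good block.

A \emph{neutral step} is a switch, or a double switch, in which each transposed pair lies within a class. It takes $O(n)$ moves and preserves the number of blocks of each type. We will show that neutral steps can detach blocks from a point, and can glue blocks together at a new point.

\begin{theorem}\label{thm:glue}
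Fix $\ell$, and let $n$ be sufficiently large. Let $S$ be a rich system, and $X$ a set of at most $\ell$ points. Let $I\subseteq X$ consist of one or two points of the same class. For $a\in I$, let $E_a\subseteq M_a$ be balanced, with all its ends in $X\setminus I$. Suppose that the sets $E_a$ have no end in common.

Then a bounded number of neutral steps give a system with a point $p\notin X$, in the class of $I$, such that:
\begin{enumerate}
\item[(a)] each $E_a$ is contained in $M_p$, and all other blocks of $S$ inside $X$ are still present;
\item[(b)] none of the moves changes a triple inside $X\setminus I$.
\end{enumerate}
\end{theorem}

The proof needs three lemmas. A \emph{list} is a sequence of points, or a sequence of ordered pairs of points. It has one or two \emph{columns}, and we require each column to lie within a class. An \emph{array} consists of a set $X$ and some lists, with no point occurring twice. To \emph{shorten} an array is to replace its lists by subsequences.

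In the next two lemmas, $|X|$, the number of lists and $k\ge5$ are fixed. The lists are assumed to be long enough in terms of these numbers only.

\begin{lemma}\label{lem:ramsey}
In any system, an array can be shortened to have lists of length $k$ with the following property. Let $w_1,\ldots,w_k$ be a column of a list $\Lambda$, and let $c,d$ be distinct points of the array outside $\Lambda$. Then one of the following holds.
\begin{enumerate}
\item[(i)] The $w_i$ lie on distinct cycles of $H_{cd}$, and these cycles contain no point of the array outside $\Lambda$.
\item[(ii)] The $w_i$ lie in order on one cycle of $H_{cd}$, at even distances. The arc $w_1\cdots w_2\cdots w_k$ contains no point of the array outside $\Lambda$.
\end{enumerate}
If $c\in X$, the same alternative holds for all $d$ in a given column.
\end{lemma}

\begin{proof}
For each tuple of at most six points $c,d,\ldots$ of the array, record how the points after $c,d$ lie in $H_{cd}$. That is, record which of them equals $c\circ d$, which share a cycle, the parities of their distances, and their cyclic order up to reversal. By the product Ramsey theorem, we can shorten so that this record depends only on the columns and elements of $X$ used, and on the relative order of the indices within each list.

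No $w_i$ equals $c\circ d$, as otherwise they all would. If no two $w_i$ share a cycle, then a point outside $\Lambda$ cannot share a cycle with all of them, and so shares a cycle with none. This gives (i).

Otherwise they all lie on one cycle. Three points of an even cycle cannot be pairwise at odd distance, so all the distances are even. Two points of a cycle cannot separate three others pairwise. Applying this to $w_1,w_2$ and to $w_1,w_5$ excludes two of the three cyclic orders for four increasing indices. So the $w_i$ lie in order.

Finally, let $z$ be a point of the array outside $\Lambda$ which lies on this cycle. For $h<i<j$, it lies in the same one of the three arcs $w_hw_i$, $w_iw_j$, $w_jw_h$, whatever the indices. Comparing the indices $1,2,3$ with $2,3,4$ shows that it is the last. This gives (ii).
\end{proof}

The next lemma is the main step. It confines one list to cycles which avoid the rest of the array.

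\begin{lemma}\label{lem:isolate}
Let $P$ be a one-column list of an array. We can make a bounded number of neutral steps, and shorten the lists to length $k$, so that the following holds. For each $x\in X$ and each point $g$ of a list other than $P$,
\begin{equation}\label{eq:iso}
\text{some $xg$-closed set contains $P$ and no other point of the array.}
\end{equation}
The steps transpose only points which are discarded from the lists.
\end{lemma}

\begin{proof}
We treat in turn each pair consisting of a point $x\in X$ and a column $G$ outside $P$, keeping the lists long enough for the later rounds. Begin the round by applying Lemma~\ref{lem:ramsey}. If $P$ satisfies (i) in the graphs $H_{xg}$, $g\in G$, there is nothing to do. So suppose that it satisfies (ii).

Let $v,v'$ be the first and last points of $P$, and $y,y'$ the first and last points of $G$. Discard the list entries containing these four points. We apply $(v\,v')$ to $M_g$ for every remaining $g\in G$, but not to $M_x$, as follows.
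\begin{enumerate}
\item[(a)] \emph{$G$ satisfies (i) in $H_{vv'}$.} Switch $v,v'$ on the cycles through $G$. They do not contain $x$.
\item[(b)] \emph{$G$ satisfies (ii) in $H_{vv'}$, and $P$ satisfies (ii) in $H_{yy'}$.} Let $\alpha$ be the arc of $H_{vv'}$ from $y$ to $y'$ through $G$. It avoids $x$. Make the double switch of Lemma~\ref{lem:double} with this arc.
\item[(c)] \emph{$G$ satisfies (ii) in $H_{vv'}$, and $P$ satisfies (i) in $H_{yy'}$.} Define $\alpha$ as in (b). Switch $y,y'$ on the cycle through $v$. This applies $(y\,y')$ to $M_v$ but not to $M_{v'}$. By $(*)$, the interior of $\alpha$ and one of $y,y'$ now form a cycle of $H_{vv'}$. Switch $v,v'$ on this cycle.
\end{enumerate}

The only other possible change to $M_x$ or $M_g$ is the transposition $(y\,y')$. It does not affect the arc of $H_{xg}$ from $v$ to $v'$ through $P$, since that arc avoids $y$ and $y'$. So the arc closes up as in $(*)$, and \eqref{eq:iso} holds for $x$ and $g$.

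A closed set found in an earlier round contains both $v$ and $v'$, and neither $y$ nor $y'$. It is invariant under both transpositions, so it remains closed.
\end{proof}

\begin{lemma}\label{lem:enrich}
Fix $\ell$ and $k$, and let $n$ be sufficiently large. Let $S$ be rich, let $|X|\le\ell$ and $a\in X$, and let $\tau$ be a good type containing the class of $a$. Then a bounded number of neutral steps, changing no triple inside $X$, produce $k$ blocks of type $\tau$ which meet $X$ exactly in $a$.
\end{lemma}

\begin{proof}
Write $\tau=C_0C_1C_2$ with $a\in C_0$. There are $\Omega(n^2)$ pairs $(g,v)\in C_0\times C_1$ with $g\circ v\in C_2$. By the K\H{o}v\'ari--S\'os--Tur\'an theorem, these include all of $G\times P$, for some disjoint sets $G,P$ outside $X$ of any required constant size.

Apply Lemma~\ref{lem:isolate} to $X,G,P$, keeping at least $2k$ points of $P$. The links of the remaining points change only by transposing discarded points within a class. So we still have $g\circ v\in C_2$ for $g\in G$ and $v\in P$. Choose $g\in G$, and switch $a,g$ on the closed set in \eqref{eq:iso}. This set avoids $X$, and now $a\circ v\in C_2\setminus X$ for every $v\in P$.
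\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:glue}]
First we pair up the ends of each $E_a$, so that the triple $auu'$ has good type for each pair $u,u'$. This is immediate if $a\in Z$ or the partition is trivial. Suppose that $a\in A_1$, say. Using Lemma~\ref{lem:enrich}, add to $E_a$ some new edges inside $A_1$, until it has at least as many ends in $A_1$ as in $Z$. Add the new ends to $X$. Now pair the ends in $A_2$ with those in $A_3$, pair each end in $Z$ with one in $A_1$, and pair the rest within $A_1$.

For each such pair $u,u'$, use Lemma~\ref{lem:enrich} to obtain a long list of $a$-edges $ss'$, with $s$ in the class of $u$ and $s'$ in the class of $u'$. In each application we protect all points found so far. Thus the lists are disjoint, and earlier ones are preserved. Add a long list $P$ of further points from the class of $I$.

Apply Lemma~\ref{lem:isolate}, and fix a remaining point $p\in P$. Let $N$ consist of $X$ and the points of the other lists. For $x\in X$ and $g\in N\setminus X$, the cycle $C_{xg}$ of $H_{xg}$ through $p$ avoids $N$. Switching $x,g$ on $C_{xg}$ applies $(x\,g)$ to $M_p$, and changes no link of a point of $N\setminus\{x,g\}$. In particular, it preserves $C_{x'g'}$ whenever $x'\ne x$ and $g'\ne g$.

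Take $a\in I$, and apply Lemma~\ref{lem:ramsey} to $X\cup\{p\}$ and the lists other than $P$. For each list belonging to $a$, we find a path in $H_{ap}$ which joins its two columns, and which begins and ends with $p$-edges. Write the list as $s_1s_1',s_2s_2',\ldots$. If the first column satisfies (i), take the cycle through $s_1$ and delete the edge $s_1s_1'$. If it satisfies (ii), start at $s_2'$ and follow the cycle away from $s_2$ until $s_1$ or $s_3$ is reached. The last edge is a $p$-edge because the distance from $s_2$ is even.

Each path avoids $X$ and all the other lists. The paths are also disjoint, since if two paths on a cycle meet then one contains an end of the other.

Suppose that the path for the pair $u,u'$ has ends $s,s'$, in the first and second columns respectively. Switch on $C_{us}$ and on $C_{u's'}$. This leaves $M_a$ unchanged, and reattaches the end edges of the path to $u$ and $u'$. When this has been done for every pair, the paths and $E_a$ together form a union of cycles of $H_{ap}$. Switch $a,p$ on these cycles. Now $E_a\subseteq M_p$, and no other block inside $X$ has been lost.

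If $I$ has a second point $b$, we have not changed the links of $b$, of the ends of $E_b$, or of the points remaining in the lists belonging to $b$. So the cycles $C_{xg}$ needed for $b$ are intact. Repeat the last three paragraphs for $b$, using the current link $M_p$. The new paths avoid $X$, and $E_b$ has no end in common with $E_a$. Hence $E_a$ stays in $M_p$, which proves (a).

Only the switches of $p$ with a point $a\in I$ can change a triple inside $X$, and any such triple contains $a$. This proves (b). All the steps were neutral, and their number depends only on $\ell$.
\end{proof}

\section{Irreducibility}\label{sec:irr}

A move inside a subsystem is also a move of the whole system. We show first that a small subsystem can be replaced by any other on the same points, and then that a large system can be broken into pieces.

\subsection{Small subsystems}\label{sec:small}

\begin{theorem}\label{thm:small}
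Fix $\ell$, and let $n$ be sufficiently large. Let $S$ have a subsystem $D$ on a set $J$ with $|J|\le\ell$, and let $D'$ be any system on $J$. Then $S$ is joined to $(S\setminus D)\cup D'$ by $O(n)$ moves.
\end{theorem}

The idea is to build a gadget around $J$, use it to make the replacement, and then dismantle it. A \emph{partial system} is a set of triples covering each pair at most once.

\begin{lemma}\label{lem:gadget}
For any systems $D,D'$ on $J$ there is a partial system $G$, each block of which has at most one point in $J$, such that $D\cup G$ can be changed into $D'\cup G$ by switching cycles within these partial systems.
\end{lemma}

\begin{proof}
We may assume that $|J|\ge7$. By (F2), $D'-D$ is a sum of octahedra $o_1+\cdots+o_q$. Let $B$ be the multiset of all their negative triples. Then each
\[
F_i=D+B+o_1+\cdots+o_i \qquad (0\le i\le q)
\]
is a multiset of triples, and $F_q=D'+B$. Each pair $xy$ of $J$ is covered the same number $\mu_{xy}\ge1$ of times by every $F_i$. Let $\mu$ be the largest of these numbers. We will represent the $F_i$ by partial systems.

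Give every triple $xyz$ of $J$ an ordered set of $\mu$ \emph{copies}. Each copy has three new points $u,v,w$, which are its \emph{apexes} for $yz,zx,xy$ respectively. A copy which is \emph{off} contributes the blocks $xvw,\ ywu,\ zuv$. A copy which is \emph{on} contributes the block $uvw$. We use the same words for its apexes.

A pair $xy$ has $k=\mu(|J|-2)$ apexes. Give it a set $Q$ of new points $\alpha_j,\beta_j$, $j\in\mathbb Z_k$, and $k$ matchings called \emph{slots}. Slot $i$ is initially $\{\alpha_j\beta_{j+i}:j\in\mathbb Z_k\}$. Add the edge $xy$ to slot 1. For $2\le i\le\mu_{xy}$, replace the edge $\alpha_i\beta_{2i}$ of slot $i$ by $y\alpha_i$ and $x\beta_{2i}$. The slots are edge-disjoint. The first $\mu_{xy}$ of them cover $Q\cup\{x,y\}$, and the others cover $Q$.

To \emph{represent} $F_i$, turn on the first $F_i(t)$ copies of each triple $t$, and turn off the rest. For each pair $xy$, assign its apexes bijectively to its slots, with those which are on in the first $\mu_{xy}$ slots. Join each apex to the edges of its slot to form blocks. The result is a partial system. Two apexes whose slots cover the same set can exchange slots, by a switch on that set.

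Suppose that $F_i$ contains $xyz$. We can move the apexes $u,v,w$ of the last copy which is on into the first slots of their pairs, and make the Pasch switch
\[
\{uvw,\ xyw,\ yzu,\ zxv\}\ \longrightarrow\ \{xyz,\ xvw,\ ywu,\ zuv\}.
\]
This \emph{releases} $xyz$ as a block. The copy is now off, and the three slots cover only their sets $Q$. Conversely, a block inside $J$ can be \emph{captured}: move the apexes of its first copy which is off into the first slots, and make the reverse switch.

To pass from $F_{i-1}$ to $F_i$, release the four negative triples of $o_i$, make the Pasch switch $o_i$, and capture the four new blocks. Note that a Pasch switch is a switch on a cycle of length 4.

Now release all triples of $D$ from a representation of $F_0$, and call the result $D\cup G$. From it we can reach a representation of $F_q$, and then release all triples of $D'$. The same copies are now on as in $G$. So exchanges of slots give $D'\cup G$.
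\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:small}]
Take $G$ from Lemma~\ref{lem:gadget}. Its size is bounded in terms of $\ell$. For each block $T$ of $G$, choose a block of $S$ which meets $J$ in $T\cap J$, so that the chosen blocks are disjoint outside $J$. Label the points of the chosen block by those of $T$.

While two points $a,b$ have the same label, glue together the chosen blocks through them, using Theorem~\ref{thm:glue} with the trivial partition. Here $X$ consists of $J$ and the points of all chosen blocks. The sets $E_a,E_b$ have no common end because $G$ is a partial system. We arrive at a system $S^+$ which contains $D$ and a copy of $G$ attached to $J$.

Since $a,b\notin J$, none of these moves changes a triple inside $J$. So the same moves are valid starting from $(S\setminus D)\cup D'$, and lead to $(S^+\setminus D)\cup D'$. By Lemma~\ref{lem:gadget}, this last system is joined to $S^+$. Each of the three sequences has $O(n)$ moves.
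\end{proof}

\subsection{Breaking a system into pieces}

Call a system \emph{graded} if, for some standard partition, all its blocks are good. Such a system consists of a Latin square on $A_1,A_2,A_3$ and subsystems on the sets $A_i\cup Z$, which share a subsystem on $Z$. By (F3), graded systems exist for all large admissible $n$. The numbers of blocks of types $A_1A_2A_3$, $A_iA_iA_i$, $A_iA_iZ$ and $ZZZ$ are
\[
m^2,\qquad m(m-r-1)/6,\qquad mr/2,\qquad r(r-1)/6.
\]
For large $n$ these all exceed $10^{-3}n^2$.

\begin{theorem}\label{thm:graded}
There is an $n_1$ such that every system of order $n\ge n_1$ is joined to a graded system by $O(n^3)$ moves.
\end{theorem}

We prove this in three lemmas, assuming throughout that $n$ is large. Regard the classes as commuting variables, so that a type is a cubic monomial. Let $\Phi(S)$ be the sum of the types of the blocks of $S$.

\begin{lemma}\label{lem:lift}
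Suppose that $S$ is rich and has at least $2500$ blocks of every type. Let $\phi=\pm(A_i-Z)(A_j-Z)(A_k-Z)$, where the indices need not be distinct. Then $O(n)$ moves give a system $S'$ with $\Phi(S')=\Phi(S)+\phi$.
\end{lemma}

\begin{proof}
The polynomial $\phi$ is the change made by a Pasch switch whose six points lie in the classes shown. So it suffices to assemble, by neutral steps, the four blocks which this switch removes. Every two of them must share one point.

Partition each link into minimal nonempty balanced sets, called \emph{cells}. A cell has at most four edges. Indeed, at a point of $A_i$ it is a minimal zero-sum collection from $\{-2,\ldots,2\}$, and at a point of $Z$ it is a minimal zero-sum collection from a group isomorphic to $\mathbb Z_2^3$. We regard a cell as a set of blocks through a point. Call two blocks \emph{adjacent} if they share a cell. Each block is adjacent to at most 9 others.

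A ball of radius 3 has at most 820 blocks. So we can choose blocks $T_1,\ldots,T_4$ of the four required types, at pairwise distance at least 4. Let $\mathcal N_h$ consist of $T_h$ and its neighbours. One at a time, move each cell which meets some $\mathcal N_h$ to a new point, using Theorem~\ref{thm:glue} with $|I|=1$. We protect all blocks of these cells throughout, and keep the same names for blocks which have moved. Afterwards two blocks of $\bigcup_h\mathcal N_h$ meet only if they share a cell. Hence the four sets $\mathcal N_h$ have no point in common with one another.

For each pair $h<h'$, glue the appropriate cells of $T_h$ and $T_{h'}$, using Theorem~\ref{thm:glue} with $|I|=2$. Each cell is used once, so $\mathcal N_h$ and $\mathcal N_{h'}$ share no point until this pair is treated. The theorem therefore applies each time, and the six applications assemble the required blocks.
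\end{proof}

\begin{lemma}\label{lem:few}
There is a constant $K$ such that $O(n^3)$ moves take any system $S$ to one which, for some standard partition, is rich and has exactly $K$ blocks of each bad type.
\end{lemma}

\begin{proof}
Choose a standard partition uniformly at random. The number of blocks of a given type has mean at least $(1-o(1))10^{-3}n^2/6$ and variance $O(n^3)$. So we can fix a partition for which every type has at least $1.5\cdot10^{-4}n^2$ blocks. Let $S^*$ be graded for this partition.

Let $\partial$ be the sum of the four partial derivatives. Then $\partial\Phi(S)$ counts the pairs of points by their classes, so it equals $\partial\Phi(S^*)$. It follows that $\Phi(S^*)-\Phi(S)$ is an integer cubic form in the variables $Y_i=A_i-Z$. Direct expansion shows that every bad type has coefficient 1 in
\[
\psi=\sum_{i\ne j}Y_i^2Y_j-5Y_1Y_2Y_3 .
\]
Write $\Phi(S^*)+K\psi-\Phi(S)=\sum_h c_h\phi_h$, where the $\phi_h$ are the ten cubic monomials in the $Y_i$, with signs chosen so that $c_h\ge0$. Let $c=\max_h c_h=O(n^2)$. Consider the polynomials
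\[
\Phi(S)+\sum_h\lfloor tc_h/c\rfloor\,\phi_h\qquad(t=0,\ldots,c),
\]
and pass from each to the next by adding one $\phi_h$ at a time.

This route stays within an absolute constant distance, independent of $K$, of the line segment from $\Phi(S)$ to $\Phi(S^*)+K\psi$. On the segment, every bad coefficient is at least $K$ and every good coefficient is at least $1.5\cdot10^{-4}n^2$. So, for a suitable constant $K$, Lemma~\ref{lem:lift} applies at each of the $O(n^2)$ stages.
\end{proof}

\begin{lemma}\label{lem:finish}
A rich system $S$ with $12K$ bad blocks is joined to a graded system by $O(n)$ moves.
\end{lemma}

\begin{proof}
We gather the bad blocks into a small subsystem, and then apply Theorem~\ref{thm:small}.

Divide the pairs into five graphs, called \emph{hosts}. These are the complete tripartite graph on $A_1,A_2,A_3$, the complete graph on $Z$, and for each $i$ the complete graph on $A_i\cup Z$ with the edges inside $Z$ removed. The good triples are exactly the triangles of the hosts.

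Let $L$ be the graph of pairs covered by bad blocks. Each host has a triangle decomposition, since graded systems exist. It still has one after the edges of $L$ are deleted, given by the good blocks of $S$. Therefore the part of $L$ in each host has even degrees and a number of edges divisible by 3. In the tripartite host, each point has equally many $L$-neighbours in the other two parts.

Choose subsets $A_i'\subseteq A_i$ of size $m'\equiv0\pmod6$ and $Z'\subseteq Z$ of size $r'\equiv1\pmod6$, which together contain all the bad blocks. Take $r'$ large in terms of $K$, and $m'$ large in terms of $r'$. By (F3), there is a system $D'$ on their union with only good blocks. So the five smaller hosts satisfy the divisibility conditions of (F4), and they still do after $L$ is deleted. Decomposing them by (F4) extends the bad blocks to a system $D$ on the same points, all of whose other blocks are good.

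For each good block of $D$, choose a block of $S$ of the same type. As $S$ is rich, these can be taken disjoint from one another and from the bad blocks. Label their points by the corresponding points of $D$. Count the bad blocks as chosen also, with each point labelled by itself.

The chosen blocks through any point form a balanced set. For the bad blocks, this is because the whole link and each good edge are balanced. While two points have the same label, glue together the chosen blocks through them by Theorem~\ref{thm:glue}, protecting all chosen blocks. The two sets have no common end because $D$ is a system, and their union is again balanced.

We obtain a copy of $D$ as a subsystem. The steps were neutral, so this copy contains every bad block. Replace it by the corresponding copy of $D'$, using Theorem~\ref{thm:small}.
\end{proof}

Theorem~\ref{thm:graded} follows from Lemmas~\ref{lem:few} and~\ref{lem:finish}.

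\subsection*{Proof of Theorem~\ref{thm:main}}

Increase $n_1$ if necessary, so that $m+r\le0.41u$ in a standard partition of any order $u\ge n_1$. Choose $n_0$ so that Theorem~\ref{thm:small} holds with $\ell=n_1$ for all $n\ge n_0$. We show by induction on $u$ that, in a system of order $n\ge n_0$, moves can replace a subsystem $D$ of order $u$ by any system $D'$ on the same points. The case $u=n$ is the theorem.

For $u<n_1$ this is Theorem~\ref{thm:small}. Otherwise, by Theorem~\ref{thm:graded} and reversibility, we may assume that $D$ and $D'$ are both graded. Relabelling inside $D$, we may assume that they have the same partition. By (F1), we can make their Latin squares equal.

Now use the induction hypothesis, for $i=1,2,3$ in turn, to replace the subsystem on $A_i\cup Z$ by that of $D'$. After each replacement $Z$ is again a subsystem, so the other sets $A_j\cup Z$ are still subsystems. This completes the replacement of $D$ by $D'$.

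An instance of order $u\ge n_1$ uses $O(u^3)$ moves, and creates three instances of order at most $0.41u$. Since $3(0.41)^2<1$, these costs sum to $O(n^3)$, and there are $O(n^2)$ instances of order less than $n_1$. Each of those uses $O(n)$ moves. \qed

\section{The long-run distribution}\label{sec:long}

We now prove Corollary~\ref{cor}. The lazy chain stays where it is with probability $1/2$, and otherwise chooses a move uniformly. A system has $\binom n3-n(n-1)/6$ choices, and an improper state has 8.

The choice $(xyz;x',y',z')$ is undone by the choice $(x'y'z';x,y,z)$ in the new state, and this pairs up all the choices. So the chain is a lazy simple random walk on a multigraph. On the component containing its starting state, it converges to the distribution proportional to the degrees. All systems have the same degree, and by Theorem~\ref{thm:main} they all lie in this component. \qed

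\section{Conclusions}

We have shown that one negative triple is enough to connect all Steiner triple systems of any large order. Because Ramsey's theorem is applied repeatedly, our $n_0$ is far beyond the reach of computation, and the conjecture remains open for the intermediate orders. We have also not excluded components consisting entirely of improper states. These would not affect sampling, since a chain started at a system never enters them.

A move changes only eight triples, so some pairs of systems need $\Omega(n^2)$ moves. We do not know whether the bound $O(n^3)$ can be improved. The main remaining question is whether the chain mixes rapidly. Our paths all pass through graded systems, which are rare, so a proof of rapid mixing would need a different choice of paths.

\begin{thebibliography}{99}
\small

\bibitem{BKLO} B. Barber, D. K\"uhn, A. Lo and D. Osthus, Edge-decompositions of graphs with high minimum degree, \emph{Adv. Math.} 288 (2016).

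\bibitem{BKLOT} B. Barber, D. K\"uhn, A. Lo, D. Osthus and A. Taylor, Clique decompositions of multipartite graphs and completion of Latin squares, \emph{J. Combin. Theory Ser. A} 151 (2017).

\bibitem{BD} F. C. Bowditch and P. J. Dukes, Fractional triangle decompositions of dense 3-partite graphs, \emph{J. Comb.} 10 (2019).

\bibitem{BH} D. Bryant and D. Horsley, A proof of Lindner's conjecture on embeddings of partial Steiner triple systems, \emph{J. Combin. Des.} 17 (2009).

\bibitem{Cam} P. J. Cameron, A generalisation of $t$-designs, \emph{Discrete Math.} 309 (2009).

\bibitem{CDG} C. Cooper, M. Dyer and C. Greenhill, Triangle-creation processes on cubic graphs, arXiv:1905.04490 (2019).

\bibitem{DP} M. Delcourt and L. Postle, Refined absorption: a new proof of the existence conjecture, preprint (2024).

\bibitem{DW} J. Doyen and R. M. Wilson, Embeddings of Steiner triple systems, \emph{Discrete Math.} 5 (1973).

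\bibitem{Dri} A. L. Drizen, Generating uniformly distributed random 2-designs with block size 3, \emph{J. Combin. Des.} 20 (2012).

\bibitem{DGG} A. L. Drizen, M. J. Grannell and T. S. Griggs, Pasch trades with a negative block, \emph{Discrete Math.} 311 (2011).

\bibitem{GLL} R. L. Graham, S.-Y. R. Li and W.-C. W. Li, On the structure of $t$-designs, \emph{SIAM J. Algebraic Discrete Methods} 1 (1980).

\bibitem{GRS} R. L. Graham, B. L. Rothschild and J. H. Spencer, \emph{Ramsey Theory}, 2nd ed., Wiley, 1990.

\bibitem{GGM} M. J. Grannell, T. S. Griggs and J. P. Murphy, Switching cycles in Steiner triple systems, \emph{Util. Math.} 56 (1999).

\bibitem{GJ} J. E. Graver and W. B. Jurkat, The module structure of integral designs, \emph{J. Combin. Theory Ser. A} 15 (1973).

\bibitem{JM} M. T. Jacobson and P. Matthews, Generating uniformly distributed random Latin squares, \emph{J. Combin. Des.} 4 (1996).

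\bibitem{KMO} P. Kaski, V. M\"akinen and P. R. J. \"Osterg{\aa}rd, The cycle switching graph of the Steiner triple systems of order 19 is connected, \emph{Graphs Combin.} 27 (2011).

\bibitem{Kee} P. Keevash, Counting designs, \emph{J. Eur. Math. Soc.} 20 (2018).

\end{thebibliography}

\end{document}
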